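\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C_\infty}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\step}[2]{\smallskip\underline{Step (#1)}. \emph{#2}\par}

\title[Monodromy of families of Drinfeld modules]{Arithmeticity of the monodromy of families of Drinfeld modules of generic characteristic}
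\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the analytic monodromy group of a non-isotrivial family of Drinfeld modules of generic characteristic without extra endomorphisms. Breuer and Pink proved that its adelic closure is open, and asked whether the group itself is arithmetic. We show that it is, for every rank, every coefficient ring and every characteristic. The proof combines the open image theorem at the place $\infty$, a descent on the ranks of unipotent elements, and the maximum principle for Poisson kernels on the Drinfeld period domain.

As an application, the preimage of such a family in the period domain has finitely many irreducible components, and their number is determined by the adelic monodromy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question about an algebraic family is \emph{whether its monodromy group is as large as its Zariski closure allows}. Over the complex numbers, Griffiths and Schmid \cite{GS} asked whether monodromy groups are always arithmetic. The examples of Deligne--Mostow \cite{DM} and Nori \cite{No} show that they are not. Groups of infinite index in the integral points of their Zariski closure are now called \emph{thin} (see Sarnak \cite{Sa}). A thin group can have open adelic closure, so an open image theorem does not exclude thinness.

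For families of Drinfeld modules, Breuer and Pink \cite{BP} proved the open image theorem and left the finer question open: \emph{can the monodromy of a family of Drinfeld modules be thin?}

We first fix the setting. Let $F$ be a global function field of characteristic $p$ with constant field $\F_q$. Fix a place $\infty$, and let $A\subset F$ be the ring of elements regular away from $\infty$. Let $F_\infty$ be the completion, $\sO_\infty$ its valuation ring, and $\C$ the completion of an algebraic closure of $F_\infty$. We normalize $|a|=\#(A/aA)$ for $0\neq a\in A$.

Let $M$ be a connected component of the moduli variety over $\C$ of Drinfeld $A$-modules of rank $r$ with a sufficiently high full level structure. It is smooth and affine, and $M^{\rm an}=\Gamma\backslash\Omega$ by \cite{Dr}. Here $\Gamma$ is a principal congruence subgroup of $\SL(\Lambda)$ for a projective $A$-module $\Lambda$ of rank $r$. Put $V=\Lambda\otimes_AF$ and $V_\infty=V\otimes_FF_\infty$. The period domain $\Omega$ parametrizes the $F_\infty$-linear embeddings $V_\infty\to\C$ up to scaling.

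Let $X\subset M$ be a smooth irreducible locally closed subvariety of positive dimension, with geometric generic point $\bar\eta$, and let $\phi$ be the family of Drinfeld modules over $X$. Choose an irreducible component $\Xi$ of the preimage of $X^{\rm an}$ in $\Omega$. The \emph{analytic monodromy group} of $\phi$ is
\[
\Delta=\operatorname{Stab}_\Gamma(\Xi).
\]

\begin{thm}[{\cite[Theorem 1.1]{BP}}]\label{thm:BP}
If $\End(\phi_{\bar\eta})=A$, then the closure of $\Delta$ in $\SL_r(\mathbb A_F^{\rm f})$ is open.
\end{thm}

\subsection{Statement of the main theorem}
Under the same hypothesis, \cite[Question 1.2]{BP} asks whether $\Delta$ is an arithmetic subgroup of $\SL_r(F)$. This is clear for $r=2$. We answer the question in full.

\begin{thm}\label{thm:main}
If $\End(\phi_{\bar\eta})=A$, then $\Delta$ has finite index in $\Gamma$. In particular, $\Delta$ is an arithmetic subgroup of $\SL_r(F)$.
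\end{thm}

The essential case is that of a curve, and it presents three difficulties.

First, a cusp gives a group of unipotent elements of $\Delta$, but this group is a priori only an $\F_p$-vector space. We show that it contains a subgroup of finite index in a sufficiently large $A$-module. For this we use a coordinate in which an element of $A$ acts as a power of Frobenius. In this coordinate the relevant equations descend to $\overline\F_p$, and the open image theorem at $\infty$ then makes their solutions $F_\infty$-linear.

Second, if the degenerate fiber has extra endomorphisms, this $A$-module can be much smaller than a lattice in the unipotent radical of a parabolic subgroup, and it need not contain a transvection. We use conjugation and commutators to lower the ranks of the available unipotent elements. The process reaches a transvection, and hence proves arithmeticity, except in one configuration. In that configuration $r$ is even, and the subspaces of $V$ attached to the cusps have dimension $r/2$ and are pairwise equal or complementary.

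Third, this configuration does occur, on Drinfeld modular curves for larger coefficient rings, and we must rule it out when $\Delta$ is Zariski dense. Here we use the global geometry of the curve. The maximum principle for a family of Poisson kernels shows that a certain ratio of periods is bounded on $\Xi$, and we prove that this ratio must then be constant.

\subsection{Connections with related work}

\subsubsection{Local monodromy and arithmeticity criteria}
Mornev \cite{Mo} and Mornev--Pink \cite{MP} describe the action of inertia on Tate modules over local fields with finite residue field. As in \cite{MP}, we work with polar parts and compare a Drinfeld module of good reduction with its special fiber. We need the discrete monodromy group and not just its adelic closure, so we use Poonen's pairing \cite{Po}, which sees every character of the period lattice. The Frobenius coordinate goes back to Drinfeld and Yu \cite{Yu}. The open image theorem at $\infty$ is due to Zywina \cite{Zy}, whose proof follows Pink's proof \cite{Pi} for the finite places.

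In characteristic zero, Venkataramana \cite{Ve} and Meiri \cite{Me} deduce finite index from Zariski density and suitable unipotent elements. Oh \cite{Oh} and Benoist--Miquel \cite{BM} treat groups containing horospherical lattices. Proposition~\ref{prop:rankone} is a function field version of a criterion of the first kind. The new group-theoretic step is Theorem~\ref{thm:group}, which assumes neither a transvection nor a horospherical lattice.

\subsubsection{Irreducibility in the period domain}
Theorem~\ref{thm:BP} bounds the number of components of the preimage of $X$ in the congruence coverings of $M$. Theorem~\ref{thm:main} shows that nothing further splits in $\Omega$.

\begin{thm}\label{thm:components}
Suppose that $\End(\phi_{\bar\eta})=A$. Then $\Delta$ is a congruence subgroup. The number of irreducible components of the preimage of $X^{\rm an}$ in $\Omega$ is finite, and equals the index $[\overline\Gamma:\overline\Delta]$ of the adelic closures. In particular, this preimage is irreducible if and only if $X$ remains irreducible in every connected congruence covering of $M$.
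\end{thm}

\subsection{Structure of this paper}
Section~\ref{sec:deg} describes the period lattice near a cusp. Sections~\ref{sec:local}, \ref{sec:group} and~\ref{sec:poisson} deal with the three difficulties above, in that order. Section~\ref{sec:proof} proves Theorems~\ref{thm:main} and~\ref{thm:components}.

\subsection{Some simplifications}\label{sec:simp}
If $r=2$, the preimage of $X^{\rm an}$ is the complement of a discrete set of classical points in the connected curve $\Omega$, so $\Delta=\Gamma$. We therefore assume the following.
\begin{itemize}
\item[] \textbf{Simplification 1}: $r\geq3$.
\end{itemize}

The pair $(X,\phi)$ is defined over a countable algebraically closed field. A $\C$-point $x$ that is generic over this field satisfies $\End(\phi_x)=A$. Endomorphisms specialize injectively, so the smooth locus of an irreducible curve in $X$ through $x$ again satisfies the hypothesis of Theorem~\ref{thm:main}. For a suitable choice of component, its monodromy group is contained in $\Delta$, and it is Zariski dense by Theorem~\ref{thm:BP}. Passing to the normalization of the closure of this curve in $M$ adds finitely many points and does not change the group. So it suffices to prove $[\Gamma:\Delta]<\infty$ in the following situation.
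\begin{itemize}
\item[] \textbf{Simplification 2}: $X$ is a smooth connected curve, finite over $M$. The space $\Xi$ is a connected component of $X^{\rm an}\times_{M^{\rm an}}\Omega$, and its stabilizer $\Delta$ is Zariski dense in $\SL(V)$.
\end{itemize}

Analytic spaces are those of Berkovich \cite{Be}. A subscript $\infty$ on an $F$-vector space denotes its tensor product with $F_\infty$. We fix a norm $\|\cdot\|$ on $V_\infty$ defined by an $\sO_\infty$-lattice, and use the induced norms on subspaces, quotients and duals. We write $f\ll g$ if $f\leq Cg$ for a constant $C>0$, and $f\asymp g$ if $f\ll g\ll f$. Finally, we fix a nonconstant element $t\in A$.

\section{Degeneration of Drinfeld modules}\label{sec:deg}
In this section we attach a subspace of $V$ to each cusp and estimate the periods near it. The results amount to a convergent form of Drinfeld's Tate uniformization \cite[\S7]{Dr}.

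\subsection{Uniformization}\label{sec:unif}
We use the following standard facts.
\begin{itemize}
\item[(a)] A point $x\in\Omega$ defines, up to scaling, a seminorm $|\cdot|_x$ on $V\otimes_F\C$ which is a norm on $V_\infty$. We have $|\gamma v|_{\gamma x}=|v|_x$. A subset of $\Omega$ is relatively compact if and only if these norms, suitably scaled, are uniformly equivalent to $\|\cdot\|$.
\item[(b)] The curve $\Xi$ is smooth, has no boundary, and is finite over $\Omega$. It is an \'etale Galois covering of $X^{\rm an}$ with group $\Delta$. The preimage of a compact subset of $X^{\rm an}$ lies in $\Delta Q$ for some finite union $Q$ of affinoids.
\item[(c)] Where the line bundle underlying $\phi$ is trivialized, each $v\in V_\infty$ is an analytic function on $\Xi$, and the values of the elements of $\Lambda$ at $x$ form the period lattice of $\phi_x$. There we take $|v|_x=|v(x)|$.
\item[(d)] (Maximum principle.) If $f$ is analytic near $x\in\Xi$ and $|f|$ has a local maximum at $x$, then $|f|$ is constant near $x$.
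\end{itemize}

\subsection{Cusps}
Since $X$ is affine, its smooth completion has a nonempty finite set of additional points, the \emph{cusps}. Near a cusp, we trivialize the line bundle by a nonzero section of the level structure that is smallest for the valuation of the cusp. By \cite[Proposition 7.1]{Dr}, $\phi$ has potentially stable reduction. In a stable model the smallest nonzero sections of the level structure are units. Hence in our trivialization the coefficients of $\phi$ are regular at the cusp, and they specialize to a Drinfeld module $\bar\psi$ over $\C$ of some rank $k\geq1$. Since $X\to M$ is finite, we have $k<r$. Put $d=r-k$.

Choose a small closed disc $D=\{|z|\leq\rho\}$, with $\rho<1$, centered at the cusp, and put $\ell=\log(1/|z|)$. A \emph{horoball} over $D$ is a connected component $H$ of the preimage of $D\setminus\{0\}$ in $\Xi$. The group $\Delta$ permutes the horoballs over $D$ transitively. Whenever we shrink $D$, we replace $H$ by a horoball contained in it. Implied constants may depend on $H$.

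\begin{lem}\label{lem:U}
If $D$ is small enough, each horoball $H$ determines a $k$-dimensional subspace $U=U_H\subset V$, with $U_{\gamma H}=\gamma U_H$, having the following properties.
\begin{itemize}
\item[(1)] The elements of $\Lambda_U=\Lambda\cap U$ come from analytic functions on $D$, whose values at $0$ form the lattice of $\bar\psi$. For $u\in U_\infty$, the number $|u|=|u|_x$ is independent of $x\in H$.
\item[(2)] $\min\{|v|_x\mid v\in\Lambda\setminus U\}$ tends to infinity with $\ell(x)$.
\end{itemize}
\end{lem}

\begin{proof}
The exponential $\exp_\phi(Y)$ is analytic on $D\times\mathbb A^1$, and its derivative in $Y$ is $1$. So each period $\lambda$ of $\bar\psi$ extends to a unique analytic germ $\lambda(z)$ with $\exp_\phi(\lambda(z))=0$. By uniqueness, $\lambda\mapsto\lambda(z)$ is $A$-linear. The lattice is finitely generated, so we may assume that all these germs converge on $D$, and that $|\lambda(z)-\lambda|<|\lambda|$ for every nonzero $\lambda$ in its $F_\infty$-span.

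At each classical point of $H$, the function $\lambda(z)$ agrees with some element of $\Lambda$. As $\Lambda$ is countable and $H$ is irreducible, it agrees identically with one of them. Let $U$ be the span of these elements. Every element of $\Lambda\cap U$ is analytic on $D$ and is a zero of $\exp_\phi$, so it is one of the $\lambda(z)$. This gives (1).

Let $R$ be different from the absolute values of all periods of $\bar\psi$. For $|z|$ small, $\exp_\phi$ and $\exp_{\bar\psi}$ have the same number of zeros in $|Y|\leq R$. This gives (2).
\end{proof}

Let $E(Y)=Y\prod_{0\neq\lambda\in\Lambda_U}(1-Y/\lambda)$. This is the exponential of a Drinfeld module $\psi$ of rank $k$ over $D$ with special fiber $\bar\psi$. For $w\in\Lambda/\Lambda_U$, put $m_w=E(w)$, an analytic function on $H$. The product formula gives
\begin{equation}\label{eq:Theta}
|E(Y)|=\Theta(\dist(Y,\Lambda_U)),\qquad
\Theta(R)=R\prod_{\lambda\in\Lambda_U,\ 0<|\lambda|<R}\frac R{|\lambda|}.
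\end{equation}
Counting lattice points shows that $\log\Theta(R)\asymp R^k$ for large $R$. We write $|w|_x$ for the quotient norm on $(V/U)_\infty$. Since $\Lambda_U$ is cocompact in $U_\infty$, Lemma~\ref{lem:U}(2) shows that, for $D$ small,
\begin{equation}\label{eq:m}
\log|m_w(x)|\asymp|w|_x^k\qquad(0\neq w\in\Lambda/\Lambda_U,\ x\in H).
\end{equation}

\begin{prop}\label{prop:cusp}
If $D$ is small enough, the following statements hold.
\begin{itemize}
\item[(1)] We have $|w|_x\asymp\ell(x)^{1/k}\|w\|$ for $w\in(V/U)_\infty$ and $x\in H$.
\item[(2)] There are a disc $D'$, a map $D'\to D$ under which $0$ is the only preimage of $0$, and a component $H'$ of $H\times_DD'$ with the following property. The stabilizer $N\subset\Delta$ of $H'$ acts trivially on $U$ and on $V/U$, and each $m_w$ descends to a meromorphic function on $D'$, with a pole of order $\asymp\|w\|^k$ at $0$.
\end{itemize}
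\end{prop}

\begin{proof}
We proceed in three steps.

\step{i}{For each $x\in H$, every $v\in\Lambda\setminus U$ has $|v|_x\gg\ell^{1/k}$, and $V$ is spanned by elements $v\in\Lambda$ with $|v|_x\ll\ell^{1/k}$.}

The roots of $\phi_t$ correspond to the classes in $t^{-1}\Lambda/\Lambda$. The classes that meet $t^{-1}\Lambda_U$ give $|t|^k$ bounded roots. The coefficients of $\phi_t$ are analytic on $D$, and its special fiber has degree $|t|^k$. So the Newton polygon shows that every other root $y$ satisfies $\log|y|\asymp\ell$. If $v'$ is a shortest element, at $x$, in the class of a nonzero root $y$, then
\begin{equation}\label{eq:root}
|y|=|v'|_x\prod_{\lambda\in\Lambda,\ 0<|\lambda|_x<|v'|_x}\frac{|v'|_x}{|\lambda|_x}\ \geq\ \Theta(|v'|_x).
\end{equation}
Hence $|v'|_x\ll\ell^{1/k}$. The elements $tv'$ generate $\Lambda/t\Lambda$, so they span $V$.

Now let $v$ be a shortest element of $\Lambda\setminus U$ at $x$. Suppose that $v\in\Lambda_U+t\Lambda$. Then $v=\lambda+tv_1$, with $\lambda$ in a fixed set of representatives of $\Lambda_U/t\Lambda_U$ and $v_1\in\Lambda\setminus U$. As $|v|_x$ is large, this gives $|v_1|_x<|v|_x$, a contradiction. So the root $y$ attached to $v/t$ has $\log|y|\asymp\ell$. For this root $|v'|_x<|v|_x$, so equality holds in \eqref{eq:root}. Thus $\ell\ll|v|_x^k$.

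\step{ii}{There are a number $\theta$ and a finite spanning set $B$ of $V/U$ such that $B=\{w\in\Lambda/\Lambda_U\mid|m_w(x)|\leq|z(x)|^{-\theta}\}$ for all $x\in H$.}

Denote the set on the right by $B(x)$. By Step (i) and \eqref{eq:m}, we can fix an irrational $\theta$ such that every $B(x)$ spans $V/U$. The elements of $B(x)$ have norm $\ll\ell^{1/k}$ and mutual distances $\gg\ell^{1/k}$. Hence $\#B(x)\leq q^{i_0}$ for some $i_0$ independent of $x$.

Write $\exp_\phi\circ E^{-1}=\sum_ie_i(z)Y^{q^i}$. The $e_i$ are analytic on $D$, and at $x$ this series is the entire function with simple zeros at the $m_w(x)$. So the maximum of $|e_i(z)||z|^{-\theta q^i}$ is attained only at indices $i\leq i_0$. Near $z=0$, each of these finitely many terms is a constant times a power of $|z|$. The exponents of the nonzero terms are distinct, because $\theta$ is irrational. After shrinking $D$, one term therefore strictly dominates, and $|m_w|\neq|z|^{-\theta}$ everywhere on $H$. Since $H$ is connected, $B(x)$ is constant.

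\step{iii}{Proof of (1) and (2).}

Using a basis contained in $B$, we get $|w|_x\ll\ell^{1/k}\|w\|$. Thus, for a small fixed $c>0$, the ball $\{w\mid|w|_x\leq c\ell^{1/k}\}$ contains a fixed $\sO_\infty$-lattice. By Step (i) it meets $\Lambda/\Lambda_U$ trivially, so its volume is bounded. It is therefore contained in a fixed $\sO_\infty$-lattice, which proves (1).

The coefficients of $\prod_{w\in B}(Y-m_w)$ are invariant under the stabilizer of $H$ and are bounded by a power of $1/|z|$. So they are meromorphic on $D$. A finite extension of the field of convergent Laurent series is again such a field. Hence this polynomial splits into linear factors with meromorphic coefficients on a suitable $D'$. On a component $H'$, each $m_w$ with $w\in B$ equals one of the roots. Therefore $N$ fixes $B$ pointwise and acts trivially on $V/U$. It acts trivially on $U$ by Lemma~\ref{lem:U}(1). So all the $m_w$ descend to $D'\setminus\{0\}$, and their growth is given by (1) and \eqref{eq:m}.
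\end{proof}

\section{Local monodromy at a cusp}\label{sec:local}
In this section we study the group $N$ of Proposition~\ref{prop:cusp}. In \S\,\ref{sec:AS} we show that the characters vanishing on $N$ satisfy certain additive equations. In \S\,\ref{sec:frob} we introduce the coordinate in which these equations can be solved, and in \S\,\ref{sec:image} we prove the main result, Theorem~\ref{thm:local}. Throughout the section we write $D$ for $D'$, and $z$ for a coordinate on it.

Let $\tau$ be the $p$-th power map, and put $\wp=\tau-1$. The \emph{adjoint} $f\mapsto f^*$ is the anti-isomorphism $\C((\tau^{-1}))\to\C((\tau))$ of skew fields that fixes $\C$ and inverts $\tau$. We use the same notation for twisted polynomials over any perfect ring $R$. For these we have $x\,f(y)\equiv f^*(x)\,y$ modulo $\wp(R)$.

\subsection{Artin--Schreier equations}\label{sec:AS}
Let $Z=\Hom(\Lambda_U,\F_p)$. It is a compact $A$-module under $(a\chi)(\lambda)=\chi(a\lambda)$. The following lemma is Poonen's duality \cite{Po} in a family.

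\begin{lem}\label{lem:poonen}
For each $\chi\in Z$ there are an analytic function $c_\chi$ on $D$ and an analytic function $y_\chi(Y)$ on $D\times\mathbb A^1$, additive in $Y$, such that
\[
y_\chi|_{\Lambda_U}=\chi,\qquad\wp(y_\chi)=c_\chi E.
\]
The map $\chi\mapsto c_\chi$ is additive, and $c_{a\chi}=\psi_a^*(c_\chi)$. The map $\chi\mapsto\bar c_\chi:=c_\chi(0)$ is continuous and injective.
\end{lem}

\begin{proof}
For $\chi\neq0$, let $E_\chi$ be the exponential of $\ker\chi$, and let $\lambda$ be a shortest element with $\chi(\lambda)=1$. Put $y_\chi=E_\chi/E_\chi(\lambda)$. Then $\wp(y_\chi)$ has the same zeros as $E$, so we can take $c_\chi=-1/E_\chi(\lambda)$. We have $0<|c_\chi|\leq1/|\lambda|$, and $|\lambda|\to\infty$ as $\chi\to0$.

In each fiber, the pair $(y_\chi,c_\chi)$ is unique. Indeed, suppose that $\wp(y)=cE$ and that $y$ vanishes on $\Lambda_U$. If $y\neq0$, then $y$ takes the value $1$ at some point. This point is not in $\Lambda_U$, so $c=0$, and then $y$ is constant, a contradiction. Uniqueness gives additivity. Moreover,
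\[
\wp(y_\chi(aY))=c_\chi\psi_a(E)=\psi_a^*(c_\chi)E+\wp(g(E))
\]
for some additive polynomial $g$, and uniqueness gives the formula for $c_{a\chi}$.
\end{proof}

For $f=\sum_nf_nz^{-n}\in\C((z))$ and a positive integer $j$ prime to $p$, put
\[
[f]_j=\sum_{e\geq0}f_{jp^e}^{1/p^e}.
\]
Then $f\in\wp(\C((z)))$ if and only if all $[f]_j$ vanish. Since $[f^p]_j=[f]_j$, these maps extend to the perfect closure of $\C((z))$.

We extend $\bar\psi$ by continuity to an embedding $F_\infty\to\C((\tau^{-1}))$. We let $\alpha\in F_\infty$ act on $\C((\tau))$ through right multiplication by $\bar\psi_\alpha^*$.

\begin{lem}\label{lem:G}
For $w\in\Lambda/\Lambda_U$ there are unique elements $G_j(w)\in\C[\tau^{\pm1}]$ with
\[
[c_\chi m_w]_j=G_j(w)(\bar c_\chi)\qquad(\chi\in Z).
\]
The maps $G_j$ are $A$-linear, and almost all of them are zero. Their $F_\infty$-linear extensions $(V/U)_\infty\to\C((\tau))$ have no common nonzero kernel.
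\end{lem}

\begin{proof}
Let $w\neq0$. Choose $a\in A$ such that $\psi_a$ has degree $h$ in $\tau$, with $p^h$ larger than the pole order of $m_w$. The constant term of $\Pi=\tau^h\psi_a^*\in\C[[z]][\tau]$ is a unit. Let $\bar\Pi$ be the value of $\Pi$ at $z=0$. Then
\[
\Pi(c_\chi)=c_{a\chi}^{p^h}\equiv\bar c_{a\chi}^{\,p^h}=\bar\Pi(\bar c_\chi)\pmod{z^{p^h}}.
\]
Inverting $\Pi$ on $z\C[[z]]$, we get $c_\chi-\bar c_\chi\equiv\Pi^{-1}(\bar\Pi-\Pi)(\bar c_\chi)$. Thus
\[
c_\chi\equiv\bar c_\chi+g(\bar c_\chi)\pmod{z^{p^h}}
\]
for a polynomial $g\in z\C[[z]][\tau]$ independent of $\chi$. This proves the existence of the $G_j(w)$, almost all of which are zero. It also shows that if $m_w$ has pole order $jp^e$, then the lowest power of $\tau$ in $G_j(w)$ is exactly $\tau^{-e}$.

Uniqueness holds because $\bar c_\chi$ takes infinitely many values. Linearity follows from $[c_\chi\psi_a(m_w)]_j=[c_{a\chi}m_w]_j$. Since $\Lambda/\Lambda_U$ is finitely generated, only finitely many maps $G_j$ are nonzero.

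Suppose that a line in $(V/U)_\infty$ is killed by all the $G_j$. Infinitely many $w\in\Lambda/\Lambda_U$ lie within bounded distance of this line. For these $w$, the $\tau$-orders of the $G_j(w)$ are bounded below. Hence the pole orders of the $m_w$ are bounded, which contradicts Proposition~\ref{prop:cusp}(2).
\end{proof}

\subsection{The Frobenius coordinate}\label{sec:frob}
We call $f\in\C((\tau))$ \emph{convergent} if $f(x)$ converges for small $x\in\C$. The convergent series form a skew subfield containing $\D=\overline\F_p((\tau))$. The open unit disc $\mathfrak m\subset\C$ is a left $\D$-vector space.

Fix $v_1,\dots,v_d\in\Lambda$ that form a basis of $V/U$. Let $L\subset\C$ be a finitely generated field containing the coefficients of $\bar\psi$ and of all $G_j(v_i)$.

\begin{lem}\label{lem:b}
There is a convergent series $b\in\overline L[[\tau]]^\times$ with the following properties.
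\begin{itemize}
\item[(1)] For every $\alpha\in F_\infty$, the element $\delta_\alpha=b\bar\psi_\alpha^*b^{-1}$ lies in $\D$.
\item[(2)] For every $\alpha$ in some open subgroup of $\sO_\infty^\times$, there is $\sigma\in\operatorname{Aut}(\overline L/L\overline\F_p)$ with $\sigma(b)=\delta_\alpha b$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\bar\psi_t=\sum_{j=0}^hg_j\tau^j$ with $g_h\neq0$. For $u=\sum_{i\geq0}u_i\tau^{-i}$, the equation $\bar\psi_tu=u\tau^h$ reads
\[
g_hu_i^{p^h}-u_i=-\sum_{j<h}g_ju_{i+j-h}^{p^j}.
\]
It has a solution with $u_i\in L^{\rm sep}$ and $u_0\neq0$. Since $j<h$ on the right, induction shows that the $|u_i|$ are bounded. So $b=u^*$ is convergent. The series $u^{-1}\bar\psi_\alpha u$ commutes with $\tau^h$, so its coefficients lie in $\F_{p^h}$. Taking adjoints gives (1).

For $\sigma$ in the Weil group of $L$, put $\rho_\infty(\sigma)=\sigma(u)\tau_q^{\deg\sigma}u^{-1}$, where $\tau_q$ is the $q$-th power map. Let $\mathcal B$ be the centralizer of $\End_{\overline L}(\bar\psi)$ in $\overline L((\tau^{-1}))$. Zywina's theorem \cite[Theorem 1.2]{Zy} applies to every Drinfeld module of generic characteristic over a finitely generated field, and says that the image of $\rho_\infty$ contains an open subgroup of $\mathcal B^\times$. Now $\mathcal B$ contains $\bar\psi(F_\infty)$. So for $\alpha$ close to $1$ we have $\bar\psi_\alpha=\rho_\infty(\sigma)$ for some $\sigma$, and comparing degrees in $\tau$ gives $\deg\sigma=0$. Then $\sigma$ fixes $\overline\F_p$ and $\sigma(u)=\bar\psi_\alpha u$. Taking adjoints gives (2).
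\end{proof}

Let $\widehat U$ be the $F_\infty$-vector space of continuous characters $U_\infty\to\F_p$. The restriction map $\widehat U\to Z$ is a local isomorphism, and we use it to identify neighborhoods of $0$. For small $\chi$ put $\beta(\chi)=b(\bar c_\chi)$. For each $a\in A$ we have $\beta(a\chi)=\delta_a\beta(\chi)$ near $0$. Setting $\beta(\chi)=\delta_t^n\beta(t^{-n}\chi)$ for large $n$, we obtain a continuous additive map $\beta:\widehat U\to\mathfrak m$. It is equivariant for $A$, hence for $F$, and by continuity
\begin{equation}\label{eq:beta}
\beta(\alpha\chi)=\delta_\alpha\beta(\chi)\qquad(\alpha\in F_\infty,\ \chi\in\widehat U).
\end{equation}
In particular, the $\D$-span $\mathcal Z$ of $\beta(\widehat U)$ has a finite basis $\zeta_1,\dots,\zeta_n$. We write each $x\in\mathcal Z^d$ as $\sum_lx_l\zeta_l$ with column vectors $x_l\in\D^d$.

\begin{lem}\label{lem:lacunary}
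Let $f$ be a row of $d$ convergent series. For all sufficiently small $x\in\mathcal Z^d$, we have $f(x)=0$ if and only if $fx_l=0$ in $\C((\tau))$ for every $l$.
\end{lem}

\begin{proof}
Nonzero elements $y\in\mathfrak m$ for which the numbers $-\log|y|$ lie in distinct cosets of $p^{\mathbb Z}$ are linearly independent over $\D$. So only finitely many cosets occur in $\mathcal Z$. Hence there is $\kappa\in(0,1)$ such that
\begin{equation}\label{eq:gap}
y,y'\in\mathcal Z,\quad|y'|<|y|\quad\Longrightarrow\quad|y'|\leq|y|^{1+\kappa}.
\end{equation}

Since $\D$ is complete and discretely valued, the right $\D$-span of the entries of $f$ has a basis of series $h_s\in\C[[\tau]]$ whose constant terms $\bar h_s$ are linearly independent over $\overline\F_p$. The $h_s$ are convergent. Write $f=\sum_sh_sg_s$ with rows $g_s\in\D^d$, and put $y_s=g_s(x)\in\mathcal Z$. The $y_s$ all vanish if and only if $g_sx_l=0$ for all $s$ and $l$, that is, if and only if $fx_l=0$ for all $l$. In this case $f(x)=0$.

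Otherwise, let $y$ be one of the $y_s$ of largest absolute value. The residue field of $\C$ is $\overline\F_p$. So \eqref{eq:gap} gives $y_s=a_sy+O(|y|^{1+\kappa})$ with $a_s\in\overline\F_p$ not all zero, and
\[
f(x)=\sum_sh_s(y_s)=\Bigl(\sum_s\bar h_sa_s\Bigr)y+O(|y|^{1+\kappa}).
\]
The absolute value takes only finitely many values on the $\overline\F_p$-span of the $\bar h_s$. The coefficient of $y$ is therefore bounded away from zero, and $f(x)\neq0$ for small $x$.
\end{proof}

\subsection{The image of local monodromy}\label{sec:image}

\begin{defn}\label{def:adm}
An element $n\in\End_F(V)$ is \emph{admissible} if $n^2=0$ and the additive group $A(n)=\{a\in A\mid1+an\in\Delta\}$ has finite index in $A$.
\end{defn}

Admissibility is preserved by multiplication by elements of $F$ and by conjugation by $\Delta$.

\begin{thm}\label{thm:local}
There is an $F$-subspace $\sN\subset\Hom_F(V/U,U)$, consisting of admissible elements, such that $\sN_\infty v=U_\infty$ for every nonzero $v\in(V/U)_\infty$.
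\end{thm}

\begin{proof}
We identify $\Hom_F(V/U,U)$ with $U^d$ by $n\mapsto(nv_i)_i$. The map $1+n\mapsto n$ then identifies $N$ with a subgroup of $\Lambda_U^d$. The Pontryagin dual of $\Lambda_U^d$ is $Z^d$. Consider its closed subgroup
\[
S=\Bigl\{\chi\in Z^d\Bigm|\sum_iG_j(v_i)(\bar c_{\chi_i})=0\text{ for all }j\Bigr\}.
\]

\step{i}{We have $N\supset S^\perp$.}

Suppose that $\chi\in Z^d$ vanishes on $N$. An element $n\in N$ changes the function $y=\sum_iy_{\chi_i}(v_i)$ on $H'$ by $\pm\chi(n)=0$. So $y$ descends to $D\setminus\{0\}$. Since $\wp(y)=\sum_ic_{\chi_i}m_{v_i}$ is meromorphic, so is $y$. Thus $\chi\in S$. We have shown that $N^\perp\subset S$, as required.

\step{ii}{Near $0$, the group $S$ coincides with an $F_\infty$-subspace $S_0$ of $\widehat U^d$.}

Let $f_j$ be the row $(G_j(v_i)b^{-1})_i$, and put
\[
\sK=\{x\in\D^d\mid f_jx=0\text{ for all }j\}.
\]
This is a right $\D$-subspace. Let $S_0$ be the group of those $\chi\in\widehat U^d$ for which every column $\beta(\chi)_l$ lies in $\sK$. By Lemma~\ref{lem:lacunary}, $S$ and $S_0$ agree near $0$.

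Take $\alpha$ and $\sigma$ as in Lemma~\ref{lem:b}(2). Since $\sigma$ fixes $\D$, the rows $\sigma(f_j)$ define the same space $\sK$. On the other hand, $\sigma(f_j)=f_j\delta_\alpha^{-1}$. Hence $\delta_\alpha\sK=\sK$. As $\sK$ has finite dimension, the set $\{\alpha\in F_\infty\mid\delta_\alpha\sK\subset\sK\}$ is a field. It contains an open set, so it equals $F_\infty$. By \eqref{eq:beta}, $S_0$ is an $F_\infty$-subspace.

\step{iii}{The group $S$ contains a closed $A$-submodule $S_1$ of finite index.}

Let $\mathcal I$ be the set of rows $g\in\C[\tau^{\pm1}]^d$ such that $\sum_ig_i(\bar c_{\chi_i})=0$ for all sufficiently small $\chi\in S_0$. It is a left module over the noetherian ring $\C[\tau^{\pm1}]$, and it contains the rows that define $S$. By Step (ii), it is stable under right multiplication by $\bar\psi_a^*$ for $a\in A$.

The set $S_1$ of common zeros of $\mathcal I$ in $Z^d$ is therefore a closed $A$-submodule of $S$. Since $\mathcal I$ is finitely generated, $S_1$ contains a neighborhood of $0$ in $S_0$. So it is open in the compact group $S$.

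\step{iv}{The $F$-span $\sN$ of $S_1^\perp$ has the required properties.}

The group $S^\perp\subset N$ has finite index in the $A$-module $S_1^\perp$. Hence every element of $\sN$ is admissible.

Suppose that $\sN_\infty v\neq U_\infty$ for some $v=\sum_i\alpha_iv_i$. Choose a nonzero $\eta\in\widehat U$ that vanishes on $\sN_\infty v$. For every $s\in F_\infty$, the character $(\alpha_is\eta)_i$ vanishes on $S_1^\perp$, so its image in $Z^d$ lies in $S_1\subset S$. For small $s$, equation \eqref{eq:beta} gives $\bar c_{\alpha_is\eta}=\bar\psi^*_{\alpha_i}(\bar c_{s\eta})$. Thus $G_j(v)(\bar c_{s\eta})=0$ for all $j$ and all small $s$. The convergent series $G_j(v)$ then have nonzero zeros tending to $0$, so they vanish. By Lemma~\ref{lem:G}, $v=0$.
\end{proof}

\section{Unipotent elements in Zariski dense groups}\label{sec:group}
In this section $\Delta$ may be any Zariski dense subgroup of $\SL(\Lambda)$, with $r\geq3$. We first give rules for producing admissible elements, and then treat the case in which one of them has rank one. The main result is Theorem~\ref{thm:group}.

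\subsection{Admissible elements and blocks}

\begin{lem}\label{lem:rules}
Let $n$ and $n'$ be admissible.
\begin{itemize}
\item[(1)] If $nn'=n'n=0$, then $n+n'$ is admissible.
\item[(2)] If $nn'=0$, then $n'n$ is admissible.
\item[(3)] If $nn'n=0$, then $n'nn'$ is admissible.
\end{itemize}
\end{lem}

\begin{proof}
Part (1) is clear. Part (2) follows from the identity
\[
(1+sn')(1+an)(1-sn')(1-an)=1+sa\,n'n.
\]
For (3), put $w=n'nn'$ and
\[
n'_a=(1+an)n'(1-an)=n'+a(nn'-n'n).
\]
Then $n'_an'_{a'}=(a'-a)w$ and $wn'_a=0$. Fix nonzero elements $s_1,s_2,s_3\in A(n')$ with sum $0$, and put $(a_1,a_2,a_3)=(s_2a,-s_1a,0)$. Then $\sum_is_in'_{a_i}=0$, and hence
\[
\prod_{i=1}^3(1+s_in'_{a_i})=1+\sum_{i<j}s_is_j(a_j-a_i)w=1+s_1s_2s_3a\,w.
\]
The left side lies in $\Delta$ whenever $s_1a,s_2a\in A(n)$. This holds for all $a$ in a subgroup of finite index in $A$.
\end{proof}

\begin{defn}
Let $0\neq I\subset K\neq V$ be subspaces of $V$. A \emph{block} of type $(I,K)$ is an $F$-subspace $\sN\subset\Hom_F(V/K,I)$, consisting of admissible elements, such that $\sN v=I$ for every $v\notin K$.
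\end{defn}

The last condition says that whenever $v\notin K$ and $\xi\in V^*$ is nonzero on $I$, there is $n\in\sN$ with $\xi(nv)\neq0$. So transposition turns a block of type $(I,K)$ into a block of type $(K^\perp,I^\perp)$ for the action of $\Delta$ on $V^*$. We refer to this as \emph{duality}.

\subsection{Elements of rank one}

\begin{prop}\label{prop:rankone}
Suppose that there is a block of type $(I,K)$ with $\dim I\geq2$ or $\codim K\geq2$. If some admissible element has rank one, then $\Delta$ has finite index in $\SL(\Lambda)$.
\end{prop}

\begin{proof}
By duality, assume that the block $\sN$ has $\dim I\geq2$. For $0\neq\xi\in V^*$, let $T(\xi)$ be the set of $u\in\ker\xi$ such that $u\otimes\xi$ is admissible. It is a subspace by Lemma~\ref{lem:rules}(1).

\step{i}{There is $\xi'$ with $\dim T(\xi')\geq2$.}

Let $u\otimes\xi\neq0$ be admissible. After conjugating it, we may assume $u\notin K$. Choose $n\in\sN$ with $nu\neq0$ and $\xi(nu)=0$. Put $u_a=u+a\,nu$ and $\xi_a=\xi-a\,\xi n$. For $a\in A(n)$, the elements $u_a\otimes\xi_a$ are $\Delta$-conjugates of $u\otimes\xi$, and their mutual products vanish. So their span consists of admissible elements. Since $A(n)$ is infinite, this span contains $u_a\otimes\xi_a$ for every $a\in F$.

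By Zariski density, $u\otimes\xi$ has a $\Delta$-conjugate $u'\otimes\xi'$ with
\[
\xi'(nu)\neq0,\qquad\xi'(nu)\xi(u')+\xi'(u)\xi(nu')\neq0.
\]
Indeed, these open conditions hold when $\xi'(u)=0$, $\xi'(nu)\neq0$ and $u'\in\ker\xi'\setminus\ker\xi$. For $a=-\xi'(u)/\xi'(nu)$ we then have $\xi'(u_a)=0$ and $\xi_a(u')\neq0$. By Lemma~\ref{lem:rules}(2), $u_a\otimes\xi'$ is admissible. The vectors $u_a$ and $u'$ are independent, because $\xi_a(u_a)=0$.

\step{ii}{We have $T(\xi')=\ker\xi'$.}

Take independent $u_1,u_2\in T(\xi')$. For $g\in\SL(V)$ put
\[
u(g)=\xi'(gu_2)gu_1-\xi'(gu_1)gu_2\in\ker\xi'.
\]
If $g\in\Delta$, then $u(g)\otimes g\xi'$ is admissible. If moreover $(g\xi')(u_1)\neq0$, then Lemma~\ref{lem:rules}(2), applied to $u_1\otimes\xi'$ and this element, gives $u(g)\in T(\xi')$. By Zariski density, $u(g)\in T(\xi')$ for all $g\in\SL(V)$. These vectors span $\ker\xi'$.

\step{iii}{The index of $\Delta$ is finite.}

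Choose a basis of $V^*$ inside $\Delta\xi'$. By Step (ii), the corresponding matrix units $E_{ij}$ with $i\neq j$ are admissible. For distinct $i,j,l$, taking commutators gives $A(E_{il})A(E_{lj})\subset A(E_{ij})$. Let $a_1,\dots,a_m$ represent $A/A(E_{il})$. The elements $a\in A(E_{lj})$ with $aa_1,\dots,aa_m\in A(E_{ij})$ form a subgroup of finite index in $A$, and each of them satisfies $aA\subset A(E_{ij})$.

Hence $\Delta$ contains all $1+\mathfrak aE_{ij}$ for some nonzero ideal $\mathfrak a$. For $r\geq3$, these matrices generate a subgroup of finite index in $\SL_r(A)$, by Tits \cite{Ti} and Bass--Milnor--Serre \cite{BMS}. Finally, $\SL_r(A)$ is commensurable with $\SL(\Lambda)$.
\end{proof}

\subsection{Descent on the rank}

\begin{thm}\label{thm:group}
Suppose that $\Delta$ has infinite index in $\SL(\Lambda)$, and that there is a block with $\dim I\geq2$ or $\codim K\geq2$. Then there is an integer $\nu\geq2$ with the following properties.
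\begin{itemize}
\item[(1)] Every block $\sN$, of type $(I,K)$, satisfies $\dim\sN=\dim I=\codim K=\nu$.
\item[(2)] If there are blocks of types $(U,U)$ and $(U',U')$, then $U=U'$ or $V=U\oplus U'$.
\end{itemize}
\end{thm}

\begin{proof}
For an admissible $n$ and a block of type $(I,K)$, consider the map $I\to V/K$ induced by $n$. We call it the \emph{compression} of $n$ to the block. If $n\neq0$, then by Zariski density its compression to some $\Delta$-conjugate of any given block is nonzero. Let $\nu$ be the least rank of a nonzero compression. Then every nonzero admissible element has rank at least $\nu$, and every block has $\dim I\geq\nu$ and $\codim K\geq\nu$.

\step{i}{There is a block $\sR$ whose type $(I_0,K_0)$ satisfies $\dim I_0=\codim K_0=\nu$.}

It suffices to find a block for which both numbers are at most $\nu$. Choose a block $\sN'$ of type $(I',K')$ and an admissible $n_0$ whose compression to $\sN'$ has rank $\nu$. After scaling $n_0$, we have $\gamma=1+n_0\in\Delta$. Put $\sN=\gamma\sN'\gamma^{-1}$, a block of type $(I,K)=(\gamma I',\gamma K')$. Since $\gamma^{\pm1}$ induces the same map $I'\to V/K'$ as $\pm n_0$, we have
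\[
\dim I/(I\cap K')=\dim I'/(I'\cap K)=\nu.
\]
The compression of $n\in\sN$ to $\sN'$ is given by a map
\[
\bar n:I'/(I'\cap K)\longrightarrow I/(I\cap K').
\]
By the minimality of $\nu$, this map is zero or bijective. Put $\sN_0=\{n\in\sN\mid\bar n=0\}$. We make two observations.

If $\dim I>\nu$, then some $n\in\sN_0$ has $nI'\neq0$. Indeed, take $v\in I'\setminus K$ and $n\in\sN$ with $0\neq nv\in I\cap K'$. Then $\bar n$ is not injective, so it is zero. Dually, if $\codim K>\nu$, then some $n\in\sN_0$ has $nV\not\subset K'$.

We now distinguish cases. If $\dim I=\codim K=\nu$, take $\sR=\sN$.

Suppose that both numbers exceed $\nu$. A vector space is not the union of two proper subspaces, so some $n\in\sN_0$ has both of the properties above. For $n'\in\sN'$ we have $n'nn'=0$. By Lemma~\ref{lem:rules}(3), the space $\sR=n\sN'n$ consists of admissible elements. It is a block of type $(nI',n^{-1}K')$. We have $\dim nI'\leq\nu$ because $n$ kills $I'\cap K$, and $\codim n^{-1}K'\leq\nu$ because $nV\subset I$.

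Suppose that $\dim I=\nu<\codim K$. Take $n\in\sN_0$ with $nV\not\subset K'$. Then $nI'\subset I\cap K'=0$. By Lemma~\ref{lem:rules}(2), $\sR=\sN'n$ is a block of type $(I',n^{-1}K')$, and again both numbers are at most $\nu$. The remaining case is dual to this one.

By Proposition~\ref{prop:rankone}, the existence of $\sR$ implies that $\nu\geq2$.

\step{ii}{Proof of (1).}

Let $\sN$ be any block, of type $(I,K)$. For $g\in\Delta$, every nonzero element in the image of
\[
\sN\longrightarrow\Hom_F(gI_0,V/gK_0)
\]
is bijective. So this image has dimension at most $\nu$. That is a closed condition on $g$, and therefore it holds for all $g\in\SL(V)$. In other words, let $v_1,\dots,v_\nu\in V$ and $\xi_1,\dots,\xi_\nu\in V^*$ be any two independent families with $\xi_i(v_j)=0$. Then the linear map
\begin{equation}\label{eq:matrix}
\sN\longrightarrow\operatorname{Mat}_\nu(F),\qquad n\longmapsto(\xi_i(nv_j))_{i,j}
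\end{equation}
has rank at most $\nu$.

Suppose that $\dim I>\nu$, and take $0\neq n\in\sN$. Since $n$ has rank at least $\nu$, we can choose the $v_j$ so that the $nv_j$ are independent. Choose the $\xi_i$ to be independent on $I$, with $\xi_i(nv_1)=0$ for all $i$ and $\xi_1(nv_2)\neq0$. Adding elements of $I$ to the $v_j$, we arrange that $\xi_i(v_j)=0$.

Since $\sN v_1=I$, the first column of \eqref{eq:matrix} alone is a map of rank $\nu$. But the image of $n$ is a nonzero matrix whose first column is zero. So \eqref{eq:matrix} has rank greater than $\nu$, a contradiction. Thus $\dim I=\nu$, and dually $\codim K=\nu$. Every nonzero element of $\sN$ is then a bijection $V/K\to I$, so $\dim\sN=\nu$.

\step{iii}{Proof of (2).}

By (1), $\dim U=\dim U'=\nu$ and $r=2\nu$. Suppose that $U\neq U'$. Some element of the first block sends a vector of $U'\setminus U$ into $U\setminus U'$. Its compression to the second block is nonzero, and has rank at most $\dim U'/(U\cap U')$. Hence $U\cap U'=0$.
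\end{proof}

\section{Poisson kernels and the position of the cusps}\label{sec:poisson}
We return to the curve $X$. The aim of this section is Theorem~\ref{thm:global}, which excludes the configuration left over by Theorem~\ref{thm:group}. We fix disjoint discs around the cusps, small enough for Section~\ref{sec:deg}. The horoballs then fall into finitely many $\Delta$-orbits.

\subsection{Poisson kernels}
We call a real function on $\Xi$ \emph{harmonic} if it is locally the sum of a constant and a rational linear combination of functions $\log|f|$, with $f$ analytic and invertible. By \S\,\ref{sec:unif}(d) and the connectedness of $\Xi$, a harmonic function that attains its supremum is constant.

Give $V_\infty$ and $F_\infty$ the Haar measures for which the unit balls have volume $1$. A nonzero $\xi\in V_\infty^*$ then determines a Haar measure $\mu_\xi$ on $\ker\xi$. Choose $v$ with $\xi(v)=1$, and define
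\[
P_\xi(x)=\int_{\ker\xi}\log\frac{|v+u|_x}{|u|_x}\,d\mu_\xi(u).
\]
The integrand vanishes for large $u$ and is integrable near $0$. By translation invariance of the measure, the integral does not depend on $v$. This function is a continuous analogue of the logarithm of the product that defines the parameter at infinity for Drinfeld modular forms \cite{BBP}.

\begin{lem}\label{lem:poisson}
The function $P_\xi$ is harmonic on $\Xi$, and $P_{\gamma\xi}(\gamma x)=P_\xi(x)$ for $\gamma\in\Delta$. If $|\xi|_x$ denotes the dual norm, then uniformly in $x$ and $\xi$,
\begin{equation}\label{eq:size}
P_\xi(x)\asymp|\xi|_x^{-r}\vol\{v\in V_\infty\mid|v|_x\leq1\}.
\end{equation}
\end{lem}

\begin{proof}
Equivariance holds because $\det\gamma=1$. Let $x$ range over a compact set. The integrand is then supported in a fixed $\sO_\infty$-lattice $\mathcal L\subset\ker\xi$. Let $\pi$ be a uniformizer of $F_\infty$. The functions $u\mapsto|v+u|_x$ on $\mathcal L$ and $u\mapsto|u|_x$ on $\mathcal L\setminus\pi\mathcal L$ are invariant under a fixed open subgroup. Summing a geometric series over the sets $\pi^i(\mathcal L\setminus\pi\mathcal L)$, we find that $P_\xi$ is a constant plus a finite sum $\sum_ja_j\log|v_j|_x$, with $a_j\in\mathbb Q$ and $\sum_ja_j=0$. So it is harmonic.

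For \eqref{eq:size}, choose $v$ of least norm $R=1/|\xi|_x$. Then $|v+u|_x=\max(R,|u|_x)$, and hence
\[
P_\xi(x)=\int_{|u|_x\leq R}\log\frac R{|u|_x}\,d\mu_\xi(u)\asymp\mu_\xi\{u\mid|u|_x\leq R\}.
\]
The last quantity is the volume of the ball of radius $R$ in $V_\infty$.
\end{proof}

\subsection{Complementary cusps}

\begin{thm}\label{thm:global}
Suppose that $r=2\nu$ with $\nu\geq2$. Then the following two conditions cannot both hold.
\begin{itemize}
\item[(a)] All the subspaces $U_H$ have dimension $\nu$, and any two of them are equal or complementary.
\item[(b)] For each $U=U_H$, the stabilizer $\Delta_U$ acts on $V/U$ through a finite group.
\end{itemize}
\end{thm}

\begin{proof}
Assume (a) and (b). We say that $\Delta$ is \emph{conformal} on a subspace of $V_\infty$ or of $V_\infty^*$ if
\[
\|\gamma v\|/\|v\|\asymp\|\gamma v'\|/\|v'\|
\]
uniformly for $\gamma\in\Delta$ and nonzero $v,v'$ in the subspace. Steps (i) and (ii) show that $\Delta$ is conformal on the $U_H$. Steps (iii) and (iv) derive a contradiction from this.

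\step{i}{For $U=U_H$ and $W=U^\perp\subset V^*$, the group $\Delta$ is conformal on $W_\infty$.}

On a fixed horoball $H_1$, Lemma~\ref{lem:U}(1) and Proposition~\ref{prop:cusp}(1) show that the unit ball of $|\cdot|_x$ has volume $\asymp\ell^{-1}$. They also show that $|\xi|_x\asymp\ell^{-1/\nu}\|\xi\|$ for $\xi\in U_{H_1}^\perp$, and that $|\xi|_x\gg1$ for all other $\xi$ in $\Lambda^*=\Hom_A(\Lambda,A)$. By \eqref{eq:size}, on $H_1$ we have
\begin{align}
P_\xi&\asymp\|\xi\|^{-r}\ell&&(0\neq\xi\in U_{H_1}^\perp),\label{eq:grow}\\
P_\xi&\ll\ell^{-1}&&(\xi\in\Lambda^*\setminus U_{H_1}^\perp).\label{eq:decay}
\end{align}
By equivariance, \eqref{eq:decay} holds with one constant for all horoballs. The horoballs with subspace $U$ form finitely many $\Delta_U$-orbits. So by (b), the estimate \eqref{eq:grow} holds uniformly on all of them. There is therefore an integer $C>0$ such that, for all nonzero $\xi,\xi'\in W\cap\Lambda^*$, the harmonic function
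\[
h=\|\xi\|^rP_\xi-C\|\xi'\|^rP_{\xi'}
\]
is negative on every horoball with subspace $U$. We claim that $h\leq0$ on all of $\Xi$.

Suppose that $T=\{x\mid h(x)\geq\varepsilon\}$ is nonempty for some $\varepsilon>0$. The function $P_\xi$ is bounded below on $T$ by a positive constant. By (a), $U$ is the only subspace $U_{H_1}$ contained in $\ker\xi$. So \eqref{eq:decay} shows that $\ell$ is bounded on the part of $T$ inside the horoballs. Hence $T\subset\Delta Q$ for a compact set $Q\subset\Xi$.

If $\gamma Q$ meets $T$, then $\|\gamma^{-1}\xi\|$ is bounded, by \eqref{eq:size}. Since $\Lambda^*$ is discrete, these $\gamma$ lie in finitely many cosets $\Delta_\xi\gamma$ of the stabilizer of $\xi$. By the uniqueness of $U$ just noted, $\Delta_\xi\subset\Delta_U$. By (b), the pointwise stabilizer $\Delta'$ of $W$ therefore has finite index in $\Delta_\xi$. Thus $T\subset\Delta'Q'$ for a compact set $Q'$. As $h$ is $\Delta'$-invariant, it attains its supremum, and so it is constant. This is impossible, since $h$ takes both signs. The claim follows.

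Fix $x_0\in\Xi$. We have $P_\xi(\gamma^{-1}x_0)=P_{\gamma\xi}(x_0)\asymp\|\gamma\xi\|^{-r}$. So the claim gives conformality on $W\cap\Lambda^*$. By homogeneity and density, it holds on $W_\infty$.

\step{ii}{The group $\Delta$ is conformal on $U_\infty$.}

Let $s_1\geq\dots\geq s_{2\nu}$ be the singular values of $\gamma\in\Delta$ on $V_\infty^*$, that is, the absolute values of its elementary divisors. The representation $\bigwedge^\nu V^*$ of $\Delta$ is irreducible. So it is spanned by the lines $\bigwedge^\nu W_j$ for finitely many $\Delta$-translates $W_j$ of $W$. On one of the $W_j$, the product of the singular values of $\gamma$ is therefore $\gg s_1\cdots s_\nu$. By Step (i) these singular values are comparable to one another, and the least of them is at most $s_\nu$. Hence $s_1\asymp s_\nu$. The same argument for $\gamma^{-1}$ gives $s_{\nu+1}\asymp s_{2\nu}$.

By the Cartan decomposition, there are thus a $\nu$-dimensional subspace $V'\subset V_\infty$ and numbers $s\geq s'$, depending on $\gamma$, such that
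\[
\|\gamma v\|\asymp\max\bigl(s\|v\bmod V'\|,\ s'\|v\|\bigr),\qquad
ss'\|\gamma\xi\|\asymp\max\bigl(s\|\xi|_{V'}\|,\ s'\|\xi\|\bigr).
\]
On unit balls, the maps $U_\infty\to V_\infty/V'$ and $V'\to V_\infty/U_\infty$ have the same cokernel. So they have the same singular values $b_1,\dots,b_\nu\geq0$. The transpose of the second map is the restriction $W_\infty\to V'^*$. It follows that the singular values of $\gamma$ on $U_\infty$ are $\asymp\max(sb_i,s')$, and that those on $W_\infty$ are $\asymp(ss')^{-1}\max(sb_i,s')$. So Step (ii) follows from Step (i).

\step{iii}{Let $g=v/w$ with $v\in V\otimes_F\C$ and $0\neq w\in\Lambda$. On any horoball $H$, over the disc $\{|z|\leq\rho\}$, we have $|g|\leq\sup_{H\cap\{|z|=\rho\}}|g|$.}

Fix $x\in H$. For small $\varepsilon>0$, let $Q_\varepsilon$ be the connected component of $x$ in $H\cap\{|z|\geq\varepsilon\}$. Let $v_0$ run through a basis of $V$ contained in $\Lambda$. By Proposition~\ref{prop:cusp}(1), we can choose $R\ll\log(1/\varepsilon)$ such that $|v_0|_x<R$, and $\dist(v_0,\Lambda_{U_H})<R$ on $Q_\varepsilon$. We may also assume that no element of $\Lambda_{U_H}$ has absolute value $R$. Then $|v_0|$ never equals $R$ on $Q_\varepsilon$. By connectedness, $|v_0|<R$ there.

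The nonzero elements of $\Lambda$ have absolute value $\gg1$ on $H$. As in the proof of Proposition~\ref{prop:cusp}(1), the norms $|\cdot|_y$ for $y\in Q_\varepsilon$ are therefore uniformly equivalent. So $Q_\varepsilon$ is compact. Moreover, $|g|\ll\log(1/\varepsilon)$ on $Q_\varepsilon$.

By the maximum principle, for each $j\geq1$ the maximum of $|g^jz|$ on $Q_\varepsilon$ is attained where $|z|=\varepsilon$ or $|z|=\rho$. Where $|z|=\varepsilon$, its values are $\ll\varepsilon\log(1/\varepsilon)^j$. Letting $\varepsilon\to0$, we get
\[
|g(x)|^j|z(x)|\leq\rho\sup_{H\cap\{|z|=\rho\}}|g|^j.
\]
Now take $j$-th roots and let $j\to\infty$.

\step{iv}{The contradiction.}

Since $\nu\geq2$, there are independent elements $v,w\in\Lambda\cap U$. The elements of $V\otimes_F\C$ that vanish on $\Xi$ form a proper $\Delta$-stable subspace, which is zero by Zariski density. So the function $v/w$ on $\Xi$ is not constant. Its image contains a disc, and hence an element $\alpha$ algebraic over $F_\infty$. Put $g=(v-\alpha w)/w$. This function is not constant and has a zero.

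The complement in $X^{\rm an}$ of the punctured open discs $\{0<|z|<\rho\}$ is compact. So its preimage lies in $\Delta Q$ for a finite union $Q$ of affinoids. By Step (iii), $\sup_\Xi|g|=\sup_{\Delta Q}|g|$. This is the supremum of the numbers
\[
|g(\gamma^{-1}y)|=\frac{|\gamma v-\alpha\gamma w|_y}{|\gamma w|_y},
\]
where $\gamma\in\Delta$ and $y$ runs through the finitely many points of the Shilov boundaries of these affinoids. By Step (ii), these numbers are bounded.

The space $V\otimes_FF_\infty(\alpha)$ has finite dimension over $F_\infty$. So the nonzero values of $|\cdot|_y$ on it lie in finitely many cosets of the discrete group $|F_\infty^\times|$. The same is then true of the numbers above, and hence their supremum is attained. By the maximum principle, $|g|$ is constant on $\Xi$. Since $g$ has a zero, it vanishes identically, a contradiction.
\end{proof}

\section{Proof of the main theorem and irreducibility}\label{sec:proof}
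We now combine Theorems~\ref{thm:local}, \ref{thm:group} and~\ref{thm:global}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work under the simplifications of \S\,\ref{sec:simp}, and suppose that $\Delta$ has infinite index. By Theorem~\ref{thm:local}, every horoball $H$ gives a block of type $(U_H,U_H)$. Horoballs exist because $X$ is affine. Since $r\geq3$, either $\dim U_H\geq2$ or $\codim U_H\geq2$. So Theorem~\ref{thm:group} applies. It gives $r=2\nu$ with $\nu\geq2$, together with condition (a) of Theorem~\ref{thm:global}. It remains to verify condition (b).

Let $U=U_H$, and let $\sN$ be the block given by Theorem~\ref{thm:local}. For $\gamma\in\Delta_U$, the sum $\sN+\gamma\sN\gamma^{-1}$ is a block by Lemma~\ref{lem:rules}(1). All blocks have dimension $\nu$, so $\gamma$ normalizes $\sN$.

For every nonzero $v\in(V/U)_\infty$, the map $n\mapsto nv$ from $\sN_\infty$ to $U_\infty$ is surjective, and hence bijective. By the compactness of unit spheres, $\|nv\|\asymp\|n\|\|v\|$. Since $\gamma(nv)=(\gamma n\gamma^{-1})(\gamma v)$, we obtain
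\[
\frac{\|\gamma(nv)\|}{\|nv\|}\asymp\frac{\|\gamma n\gamma^{-1}\|}{\|n\|}\cdot\frac{\|\gamma v\|}{\|v\|},
\]
uniformly in $\gamma\in\Delta_U$ and nonzero $n$ and $v$. Take the supremum over $n$. The left side becomes the operator norm of $\gamma$ on $U_\infty$, which does not depend on $v$. So all singular values of $\gamma$ on $(V/U)_\infty$ are comparable. Their product is $1$, because $\gamma$ preserves the lattice $\Lambda/\Lambda_U$. The image of $\Delta_U$ in $\operatorname{GL}((V/U)_\infty)$ is thus bounded and discrete, and hence finite.

So (a) and (b) both hold, which contradicts Theorem~\ref{thm:global}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:components}]
For $r=2$ we have $\Delta=\Gamma$. For $r\geq3$, every arithmetic subgroup of $\SL_r(F)$ is a congruence subgroup, by \cite{BMS}. So in both cases $\Delta$ is a congruence subgroup, by Theorem~\ref{thm:main}. Hence $\Gamma/\Delta\to\overline\Gamma/\overline\Delta$ is a bijection of finite sets.

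The group $\Gamma$ permutes the components of the preimage of $X^{\rm an}$ in $\Omega$ transitively, so they correspond to $\Gamma/\Delta$. Likewise, for a congruence subgroup $\Gamma'\subset\Gamma$, the components of the preimage in $\Gamma'\backslash\Omega$ correspond to $\Gamma'\backslash\Gamma/\Delta$. Taking $\Gamma'$ normal in $\Gamma$ and contained in $\Delta$ proves the last assertion.
\end{proof}

\end{document}
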